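\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newenvironment{proof}{\par\medskip\noindent{\bf Proof.~}}{\unskip\nolinebreak\hspace{0.5ex}\rule{1ex}{1ex}\par\medskip}
\numberwithin{equation}{section}

\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\case}[1]{\medskip\noindent{\bf Case #1} }

\begin{document}

\title{Exact Structure of Graphs with\\ the Minimum Number of Cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the minimum number of $r$-cliques in a graph with $n$ vertices and $e$ edges, for all $r$, $n$ and $e$, and list all graphs that attain it whenever it is positive. This proves a conjecture of Lov\'asz and Simonovits from 1975. The proof is an elementary induction on the number of vertices.
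\end{abstract}

\section{Introduction}

Let $T_\ell(n)$ be the \emph{Tur\'an graph}, that is, the complete $\ell$-partite graph on $n$ vertices with parts as equal as possible, and let $t_\ell(n)$ be its size. Write $K_r(G)$ for the number of $r$-cliques in a graph $G$, with $K_0(G)=1$. Mantel~\cite{Man} for $r=3$ and Tur\'an~\cite{Tur} in general proved that $T_{r-1}(n)$ is the only graph with $n$ vertices, at least $t_{r-1}(n)$ edges and no $r$-clique.

In 1941 Rademacher showed that one edge beyond $t_2(n)$ already forces $\floor{n/2}$ triangles. Erd\H{o}s~\cite{Erd55} then asked for the value of
$$
g_r(n,e)=\min\{K_r(G): G\mbox{ is an $(n,e)$-graph}\},
$$
where an \emph{$(n,e)$-graph} has $n$ vertices and $e$ edges. After work of Bollob\'as~\cite{Bol}, Fisher~\cite{Fis} and many others, $g_r(n,e)$ was found up to an error $o(n^r)$ by Razborov~\cite{Raz} for $r=3$, by Nikiforov~\cite{Nik} for $r=4$, and by Reiher~\cite{Rei} for all $r$. Recent extensions of this asymptotic result appear in~\cite{LLZ,MWZ}.

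Here is the construction that gives the upper bound; we follow~\cite{LPS,LP}. Let $I_j$ be the edgeless graph of order $j$, and let $G\vee H$ denote the join of $G$ and $H$. Given $1\le e\le\binom n2$, define $k\ge2$ by $t_{k-1}(n)<e\le t_k(n)$ and put
$$
\theta(i)=i(n-i)+t_{k-1}(n-i)\qquad\mbox{for integers }i\le n.
$$
For $i\ge 0$ this is the size of $T_{k-1}(n-i)\vee I_i$. Let $b$ be the least positive integer with $\theta(b)\ge e$, and let
$$
c=\left\lfloor\frac{n-b}{k-1}\right\rfloor,\qquad m=\theta(b)-e,\qquad A=T_{k-2}(n-b-c).
$$
We call $(k,b,c,m)$ the \emph{parameters} of $(n,e)$, and of any $(n,e)$-graph. They satisfy $0\le m\le c-b$. The join of $A$ with a triangle-free $(b+c,\,bc-m)$-graph has $n$ vertices and $e$ edges, and its number of $r$-cliques is
\begin{equation}\label{h}
h_r(n,e)=K_r(A)+(b+c)K_{r-1}(A)+(bc-m)K_{r-2}(A).
\end{equation}
We also set $h_r(n,e)=0$ for $e\le0$.

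\begin{conjecture}[Lov\'asz and Simonovits~\cite{LS76}]\label{cj}
Let $r\ge3$ and let $n$ be sufficiently large in terms of $r$. Then, for every $e\le\binom n2$, the minimum $g_r(n,e)$ is attained by a complete multipartite graph with a triangle-free graph added inside one part.
\end{conjecture}

Liu and Pikhurko~\cite{LP} showed that the conjecture is equivalent to the equality $g_r(n,e)=h_r(n,e)$ for large $n$. Lov\'asz and Simonovits~\cite{LS83} proved it for each fixed $k$ when $e\le t_{k-1}(n)+\alpha n^2$, where $\alpha=\alpha(r,k)>0$ is small. Liu, Pikhurko and Staden~\cite{LPS} proved it for $r=3$ when the edge density is bounded away from $1$. We prove it in full, and without any assumption on $n$.

\begin{theorem}\label{th:value}
For all $r\ge3$, $n\ge 1$ and $0\le e\le\binom n2$ we have $g_r(n,e)=h_r(n,e)$.
\end{theorem}

To describe the extremal graphs, consider the following four types of $(n,e)$-graphs.
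\begin{itemize}
\item[(E1)] The graphs $A\vee U$, where $U$ is a triangle-free $(b+c,\,bc-m)$-graph.
\item[(E2)] The graphs obtained from $T_{k-1}(n-b)\vee I_b$ by deleting $m$ edges, each between $I_b$ and a part of $T_{k-1}(n-b)$ of size $c$, so that no vertex of $I_b$ loses edges to two different parts.
\item[(E3)] If $m=0$ and $k-1$ does not divide $n-b$: the graphs given by the rules (E1) and (E2) with $(b+1,\,c-b)$ in place of $(b,m)$, and thus with $T_{k-2}(n-b-c-1)$ in place of $A$.
\item[(E4)] If $b=1$: the graphs obtained from $T_{k-1}(n)$ by adding $c-m$ edges inside parts of size $c+1$, so that no part spans a triangle.
\end{itemize}

\begin{theorem}\label{th:structure}
Let $r\ge3$ and $t_{r-1}(n)<e\le\binom n2$. An $(n,e)$-graph $G$ satisfies $K_r(G)=g_r(n,e)$ if and only if it is of type {\rm(E1)}, {\rm(E2)} or {\rm(E3)}, or $r=3$ and it is of type {\rm(E4)}.
\end{theorem}

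These families are not new. Theorem~\ref{th:structure} was conjectured for $r=3$ in~\cite{LPS}, where it is proved for large $n$ and edge density bounded away from $1$. For $r\ge4$ and large $n$ it was conjectured in~\cite{LP}.

Our starting point was the theorem of Pikhurko and Razborov~\cite{PR} that an $(n,e)$-graph with $g_3(n,e)+o(n^3)$ triangles differs in $o(n^2)$ adjacencies from a graph of type (E1). It was proposed there as a step towards Conjecture~\ref{cj}, and was extended to $r\ge4$ by Kim, Liu, Pikhurko and Sharifzadeh~\cite{KLPS}. Theorem~\ref{th:structure} is the exact counterpart of these results: for extremal graphs it leaves no adjacency undetermined, whatever $n$ and $r$ are. (We do not reprove the statements about almost extremal graphs.) We use neither these results nor the asymptotic value of $g_r(n,e)$, so we also obtain a new proof of the theorems of Razborov, Nikiforov and Reiher.

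Section~\ref{constr} collects properties of $h_r$ and of the four types, and reduces both theorems to one inductive statement, Theorem~\ref{th:ind}. Its proof is outlined in Section~\ref{sketch} and given in Section~\ref{proof}.

\section{The Extremal Construction}\label{constr}

We write $v(G)$ and $e(G)$ for the order and size of $G$, and $x^+=\max(x,0)$. For a vertex $x$, let $C_x$ be the set of vertices \emph{not} adjacent to $x$; in particular $x\in C_x$. We use the elementary fact that $T_\ell(n)$ has the most cliques of each order among all $\ell$-partite graphs with at most $n$ vertices (see~\cite{Zyk}).

For every integer $i\le n$ we have
\begin{equation}\label{theta}
\theta(i)-\theta(i-1)=\left\lfloor\frac{n-i}{k-1}\right\rfloor-i+1,
\end{equation}
which is positive for $i\le n/k$. As $\theta(0)=t_{k-1}(n)$ and $\theta(\floor{n/k})=t_k(n)$, this gives $0\le m\le c-b$ and $h_r(n,t_k(n))=K_r(T_k(n))$.

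We use \eqref{h} also for $r=2$, where it gives $h_2(n,e)=e$. For all $r\ge2$,
\begin{equation}\label{slope}
h_r(n,e)-h_r(n,e-1)=K_{r-2}(A).
\end{equation}
This is clear if $m<c-b$. If $m=c-b$, then $e-1=\theta(b-1)$, and \eqref{h} with $m+1$ in place of $m$ counts the $r$-cliques of $A\vee I_{c+1}\vee I_{b-1}=T_{k-1}(n-b+1)\vee I_{b-1}$, as required. Hence $h_r(n,e)$ is non-decreasing in $e$, and strictly increasing for $e\ge t_{r-1}(n)$.

\begin{lemma}\label{lm:linear}
Let $T=T_\ell(p)$ with $p\ge\ell\ge1$, let $a=\floor{p/\ell}$, and let $T^-$ be $T$ with one part of size $a$ removed. Let $\rho\ge2$, $j\ge-p$ and $\pi\ge0$ be integers such that $j\le0$ or $\pi\le a+1-j$. Put $e^*=e(T)+jp-\pi$. Then
$$
h_\rho(p+j,e^*)\ge K_\rho(T)+jK_{\rho-1}(T)-\pi K_{\rho-2}(T^-).
$$
If $j\ge1$, then equality holds and $e^*\ge t_\ell(p+j)$.
\end{lemma}

\begin{proof}
If $1\le j\le a$ and $\pi\le a-j$, then $(p+j,e^*)$ has parameters $(\ell+1,j,a,\pi)$ and the statement is just~\eqref{h}. The case $1\le j\le a$, $\pi=a+1-j$ follows by~\eqref{theta} and~\eqref{slope}. If $j=a+1$, then $\pi=0$ and $T\vee I_j=T_{\ell+1}(p+j)$.

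Now let $j\le0$ and $n'=p+j$. Let $B_i$ be $T_\ell(i)$ with a largest part removed. Then $B_i\subseteq B_{i+1}$, $B_p\subseteq T^-$, and $T_\ell(i)$ arises from $T_\ell(i-1)$ by adding a vertex with neighbourhood $B_i$. Put
$$
\eta=K_{\rho-2}(B_{\min(n'+1,p)}),\qquad \Lambda=\sum_{i=n'+1}^p\bigl(p-v(B_i)\bigr),
$$
so that $e^*=t_\ell(n')-\Lambda-\pi$.

If $1\le e'\le t_\ell(n')$ and $(n',e')$ has parameters $(k',b',c',m')$, then $k'\le\ell$ and $n'\le(k'-1)(b'+c')$. So $T_{k'-2}(n'-b'-c')$ is $(\ell-1)$-partite and has at most $v(B_{n'})$ vertices. By~\eqref{slope}, we have $h_\rho(n',e')-h_\rho(n',e'-1)\le\eta$. Therefore
$$
h_\rho(n',e^*)\ge K_\rho(T_\ell(n'))-\eta(\Lambda+\pi).
$$

For $n'<i\le p$, build $T$ from $B_i$ by first restoring the removed part of $T_\ell(i)$ and then passing through $T_\ell(i+1),\dots,T_\ell(p)$. Each new vertex creates at least $\eta$ cliques of order $\rho-1$, so $K_{\rho-1}(T)\ge K_{\rho-1}(B_i)+\eta(p-v(B_i))$. Summing over $i$ gives
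$$
-jK_{\rho-1}(T)\ge K_\rho(T)-K_\rho(T_\ell(n'))+\eta\Lambda.
$$
The last two displays and $\eta\le K_{\rho-2}(T^-)$ imply the lemma.
\end{proof}

Let $\E(n,e)$ consist of all graphs of types (E1)--(E4), and let $\E(n,0)=\{I_n\}$. Note that if $k-1$ divides $n-b$ and $m=0$, then all members of $\E(n,e)$ are of type~(E1).

\begin{lemma}\label{lm:family}
Let $(n,e)$ have parameters $(k,b,c,m)$.
\begin{itemize}
\item[\rm(a)] If $e=t_k(n)$, then $\E(n,e)=\{T_k(n)\}$.
\item[\rm(b)] Suppose that $m>0$ and that $G\in\E(n,e)$ has a vertex $x$ with $|C_x|=b$. Then $G$ is of type {\rm(E2)}, and the vertices $y$ with $|C_y|=b$ are exactly those vertices of $I_b$ that lost no edge.
\item[\rm(c)] If $G\in\E(n,e-1)$ has distinct non-adjacent vertices $x,y$ with $|C_x\cup C_y|=b+c$, then $G+xy\in\E(n,e)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Here $m=0$, and all parts of $T_{k-1}(n-b)$ have size at most $b+1$. In types (E1) and (E3) the triangle-free graph is a Tur\'an graph by Mantel's theorem, and no edge is ever deleted under rule (E2). In type (E4), either a single edge is added or there is a single part of size $c+1$, so the graph is of type (E1).

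(b) We have $c>b$, and type (E3) does not occur. In type (E4) the vertex $x$ would need $c>c-m$ added edges. In type (E1) we have $x\in V(U)$. The neighbourhood $Y$ of $x$ in $U$ is an independent set of size $c$, and $m$ is the number of non-edges between $C_x$ and $Y$ minus $e(G[C_x])$. Take a maximal matching in $G[C_x]$, say with $i$ edges. As $U$ is triangle-free, each of them sends at least $c$ non-edges to $Y$ and meets at most $b-1$ edges of $G[C_x]$, itself included. So $m\ge i(c-b+1)$, which forces $i=0$. Thus $G$ is of type (E2). The last assertion holds since $|C_y|\ge c$ for all $y$ outside $I_b$.

(c) The set $C_x\cup C_y$ lies in one component $Z$ of the complement of $G$, so $|Z|\ge b+c$. We first check that $G$ is given by one of the rules (E1), (E2), (E4) with $m+1$ in place of $m$. This is clear if $m<c-b$. If $m=c-b$ and $b=1$, then $G=T_{k-1}(n)$ by~(a), which is given by (E4). If $m=c-b$ and $b\ge2$, then $(n,e-1)$ has parameters $(k,b-1,c',0)$ with $c'\in\{c,c+1\}$. When $c'=c+1$, the number $k-1$ divides $n-b+1$, so $G$ is of type (E1). When $c'=c$, the bound on $|Z|$ leaves only type (E3). In both cases $G$ has the stated form.

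If $|Z|=b+c$, then $x$ and $y$ have no common neighbour in $Z$, so $G+xy$ is of type (E1) when $b\ge2$ and of type (E4) when $b=1$. If $|Z|>b+c$, then $G$ is given by (E2) and the deleted edges go to at least two parts, so $b\ge2$. We would have $|C_x\cup C_y|\le c+b-1$ if $x,y$ were in one part of size $c$, and $|C_x\cup C_y|\le b+m+1\le c+1$ if both were in $I_b$. So $xy$ is a deleted edge and $G+xy$ is of type (E2).
\end{proof}

The main work goes into the following statement.

\begin{theorem}\label{th:ind}
Let $r\ge3$ and let $G$ be an $(n,e)$-graph with $K_r(G)\le h_r(n,e)$. Then $K_r(G)=h_r(n,e)$. Moreover, if $r=3$ or $e\ge t_{r-1}(n)$, then $G\in\E(n,e)$.
\end{theorem}

It clearly implies Theorem~\ref{th:value}. To deduce Theorem~\ref{th:structure}, we count the $r$-cliques in each type, for $k\ge r$. Type (E1) has $h_r(n,e)$ of them by definition. So does type (E2), since each deleted edge destroys $K_{r-2}(A)$ cliques and no clique contains two deleted edges. By the same argument, a graph of type (E3) has as many $r$-cliques as $T_{k-2}(n-b-c-1)\vee I_{c+1}\vee I_b$, which is of type (E2).

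In type (E4), exactly $h_r(n,e)$ of the $r$-cliques contain at most one added edge. There are further $r$-cliques if and only if $r\ge4$ and edges were added to at least two parts. If they were added to one part only, then the graph is of type (E1). This gives Theorem~\ref{th:structure}.

\section{Sketch of Proof of $K_r(G)\ge h_r(n,e)$}\label{sketch}

This section is informal and is not used later.

Fix an integer $\sigma$ and let $A_\sigma=T_{k-2}(n-\sigma)$. The number of $r$-cliques in the join of $A_\sigma$ with a triangle-free graph of order $\sigma$ is a linear function $L_\sigma$ of the number of edges. Between $t_{k-1}(n)$ and $t_k(n)$ the function $h_r(n,\cdot)$ is concave and lies below these lines. So it is enough to prove $K_r(G)\ge L_\sigma$ for one value of $\sigma$, which may depend on $G$.

To find it, we compare the size of \emph{every} induced subgraph $G-S$ with that of $A_\sigma\vee I_{\sigma-|S|}$. Suppose that no $G-S$ has fewer edges, while some $G-N$ has exactly as many. Delete the vertices of $N$ one by one. The $r$-cliques lost at each step correspond to the $(r-1)$-cliques of an induced subgraph, so induction bounds their number from below by a linear function of the current degree. These bounds and the bound for $G-N$ add up to exactly $L_\sigma$.

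If $\sigma$ could vary continuously, we would decrease it until this situation occurs. For integer $\sigma$ we can only ensure that all deficits of edges are small. The same count then reduces the theorem to an inequality between deficits that does not involve $r$, see~\eqref{key}. We apply it to a set with the largest relative deficit and use the fact that deficits are integers.

Some ingredients are borrowed. Deleting one vertex or one edge (Claims~\ref{cl:vertex} and~\ref{cl:edge}) is the discrete form of the variational conditions of Razborov~\cite{Raz}, and induction is applied to neighbourhoods in~\cite{Raz,Rei}. Removing the non-neighbours of a vertex goes back to the proofs of Tur\'an's theorem by Zykov~\cite{Zyk} and Erd\H{o}s~\cite{Erd70}.

\section{Proof of Theorem~\ref{th:ind}}\label{proof}

We use induction on $n$ and, for fixed $n$, on $e$, treating all $r$ simultaneously. If $e\le t_{r-1}(n)$, then $h_r(n,e)=0$ and $G$ has no $r$-clique. In this case $G=T_{r-1}(n)$ if $e=t_{r-1}(n)$, and $G$ is edgeless or of type (E1) if $r=3$. So assume that the parameters $(k,b,c,m)$ of $(n,e)$ satisfy $k\ge r$. Let
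$$
h=h_r(n,e),\qquad s=b+c,\qquad \tau=b+\left\lceil\frac{n-b}{k-1}\right\rceil.
$$
Thus $\tau=s$ if $k-1$ divides $n-b$, and $\tau=s+1$ otherwise.

For an integer $\sigma$ with $0\le\sigma\le\tau$, let $A_\sigma=T_{k-2}(n-\sigma)$. Let $c_\sigma\ge1$ be its smallest part size, and let $A_\sigma^-$ be $A_\sigma$ with one such part removed. Define
\begin{gather*}
b_\sigma=\sigma-c_\sigma-1,\qquad q_\sigma=e-e(A_\sigma)-\sigma(n-\sigma),\qquad m_\sigma=b_\sigma(c_\sigma+1)-q_\sigma,\\
L_\sigma=K_r(A_\sigma)+\sigma K_{r-1}(A_\sigma)+q_\sigma K_{r-2}(A_\sigma),\qquad \omega_\sigma=K_{r-3}(A_\sigma^-).
\end{gather*}
We have $\omega_\sigma>0$ since $k\ge r$, and $q_\sigma>0$ since $e>t_{k-1}(n)$. Also, $m_\sigma=\theta(b_\sigma)-e$. If $\sigma\le s$, then $b_\sigma<b$, so $m_\sigma<0$ by~\eqref{theta}. If $\sigma=s+1$, then $(b_\sigma,c_\sigma,m_\sigma)=(b,c,m)$.

\begin{claim}\label{cl:lines}
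We have $L_\sigma\ge h+m_\sigma^+\omega_\sigma$, with strict inequality if $\sigma<s$.
\end{claim}

\begin{proof}
We have $A_\sigma=A_\sigma^-\vee I_{c_\sigma}$, $A_{\sigma-1}=A_\sigma^-\vee I_{c_\sigma+1}$ and $q_{\sigma-1}=q_\sigma-b_\sigma$. Expanding in terms of the clique counts of $A_\sigma^-$ gives $L_\sigma-L_{\sigma-1}=m_\sigma\omega_\sigma$. It remains to note that $L_s=h$.
\end{proof}

For $S\subseteq V(G)$ define $f_\sigma(S)=|S|-b_\sigma$ and the \emph{deficit}
$$
\pi_\sigma(S)=e(A_\sigma)+(\sigma-|S|)(n-\sigma)-e(G-S).
$$
Since $e(A_{\sigma-1})=e(A_\sigma)+n-\sigma-c_\sigma$, we have
\begin{equation}\label{shift}
\pi_{\sigma-1}(S)=\pi_\sigma(S)-f_\sigma(S).
\end{equation}

\begin{claim}\label{cl:link}
Let $S\ne\emptyset$ satisfy $\pi_\sigma(S)^+\le f_\sigma(S)$, and let $\rho\in\{r-1,r\}$. Then
$$
K_\rho(G-S)\ge K_\rho(A_\sigma)+(\sigma-|S|)K_{\rho-1}(A_\sigma)-\pi_\sigma(S)^+K_{\rho-2}(A_\sigma^-).
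$$
Equality implies that $K_\rho(G-S)=h_\rho(n-|S|,e(G-S))$. The inequality is strict if $\rho=r-1$, $|S|\le\sigma$ and $\pi_\sigma(S)<0$.
\end{claim}

\begin{proof}
Apply the induction hypothesis, the monotonicity of $h_\rho$, and Lemma~\ref{lm:linear} with $T=A_\sigma$, $j=\sigma-|S|$ and $\pi=\pi_\sigma(S)^+$. In the last case we have $e(G-S)>e^*\ge t_{k-2}(n-|S|)$, and $h_{r-1}$ is strictly increasing in this range.
\end{proof}

\begin{claim}\label{cl:vertex}
Let $v$ be a vertex of maximum degree. Then $|C_v|\ge b$ and $\pi_\tau(C_v)\ge0$.
\end{claim}

\begin{proof}
Let $d=|C_v|$ and $e'=e(G-v)$. Let $\theta'(i)=i(n-1-i)+t_{k-1}(n-1-i)$. Deleting a vertex of minimum degree from $T_{k-1}(n-b)\vee I_b$ leaves $\theta'(b)$ edges, so
$$
e'\le(1-2/n)e\le(1-2/n)\theta(b)\le\theta'(b)\le t_k(n-1).
$$
Let $b'\le b$ be the least non-negative integer with $\theta'(b')\ge e'$, and let $\sigma=b'+\ceil{(n-b')/(k-1)}$. Then $\ceil{n/(k-1)}\le\sigma\le\tau$. The average degree of $G$ exceeds the minimum degree of $T_{k-1}(n)$, so $d<\sigma$. We have
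$$
h_r(n-1,e')\ge K_r(A_\sigma)+(\sigma-1)K_{r-1}(A_\sigma)+(q_\sigma-\sigma+d)K_{r-2}(A_\sigma).
$$
Indeed, this is~\eqref{h} if $b'\ge1$. If $b'=0$, it is Lemma~\ref{lm:linear} with $j=0$ and $T=T_{k-1}(n-1)=A_\sigma\vee I_{\sigma-1}$. The right-hand side equals $L_\sigma-K_{r-1}(A_\sigma\vee I_{\sigma-d})$. Since $K_r(G-v)+K_{r-1}(G-C_v)=K_r(G)\le L_\sigma$, induction gives
\begin{equation}\label{fewv}
K_{r-1}(G-C_v)\le K_{r-1}(A_\sigma\vee I_{\sigma-d}).
\end{equation}

If $d<b$, then $e>\theta(d)$, and so $e(G-C_v)\ge e-d(n-d)>t_{k-1}(n-d)$. By induction, $K_{r-1}(G-C_v)>K_{r-1}(T_{k-1}(n-d))$. This contradicts~\eqref{fewv}, because $A_\sigma\vee I_{\sigma-d}$ is $(k-1)$-partite.

Thus $d\ge b$, and $f_i(C_v)\ge0$ for all $i\le\tau$. Now~\eqref{fewv} and the strict case of Claim~\ref{cl:link} give $\pi_\sigma(C_v)\ge0$. Hence $\pi_\tau(C_v)\ge0$ by~\eqref{shift}.
\end{proof}

From now on, let $\sigma$ be the largest integer with $1\le\sigma\le\tau$ such that
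\begin{equation}\label{level}
\pi_\sigma(S)<f_\sigma(S)\quad\mbox{for every $S\subseteq V(G)$ with }f_\sigma(S)\ge0.
\end{equation}
The value $\sigma=1$ has this property by~\eqref{shift}, as $\pi_0(S)\le t_{k-2}(n)-e<0$. We drop the subscript from $\pi_\sigma$, $f_\sigma$ and $\omega_\sigma$, and write
$$
(\beta,\kappa,\mu)=(b_\sigma,c_\sigma,m_\sigma),\qquad\mbox{so that }\sigma=\beta+\kappa+1.
$$
By Claim~\ref{cl:vertex}, $f(C_x)\ge0$ for every vertex $x$.

Call a set $S$ \emph{admissible} if $f(S)\ge0$ and $\pi(S)\ge0$. Such a set has $f(S)\ge1$ by~\eqref{level}, and it is non-empty because $\pi(\emptyset)=-q_\sigma$. Admissible sets exist. If $\sigma=\tau$, take $C_v$ from Claim~\ref{cl:vertex}. Otherwise, by~\eqref{shift}, take any set that violates~\eqref{level} for $\sigma+1$.

\begin{claim}\label{cl:edge}
We may assume that $|C_x\cup C_y|\ge\sigma$ for every edge $xy$.
\end{claim}

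\begin{proof}
Suppose that $C_x\cup C_y\subseteq S$, where $|S|=\sigma-1\le s$. By~\eqref{shift} and~\eqref{level}, $e(G-S)>e(A_{\sigma-1})$. If $r\ge4$, then by induction the number of $r$-cliques containing $xy$ is at least
$$
K_{r-2}(G-S)>K_{r-2}(A_{\sigma-1})\ge K_{r-2}(A).
$$
Induction for $G-xy$ and~\eqref{slope} give $K_r(G)>h$, a contradiction.

If $r=3$, then $xy$ lies in $n-|C_x\cup C_y|\ge n-s=K_1(A)$ triangles, and the same argument gives $K_3(G)\ge h$. So equality holds throughout. Thus $|C_x\cup C_y|=s$ and $G-xy\in\E(n,e-1)$, and the theorem follows from Lemma~\ref{lm:family}(c).
\end{proof}

For a set $S$, let $e(S)=e(G[S])$, and let $\bar e(S)$ be the number of non-adjacent pairs with exactly one vertex in $S$. Counting edges gives, for disjoint sets $S$ and $Y$,
\begin{align}
\pi(S\cup Y)&=\pi(S)-\sum_{y\in Y}\bigl(|S\cup C_y|-\sigma\bigr)-e(Y),\label{add}\\
\pi(S)&=(\kappa+1-|S|)f(S)+\mu+e(S)-\bar e(S),\label{piform}\\
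\sum_{x\in S}|C_x|&=|S|^2+\bar e(S)-2e(S).\label{degsum}
\end{align}
Given a linear order on $S$ and $x\in S$, let $S_x$ consist of $C_x$ and all vertices of $S$ that precede $x$. By~\eqref{add} and Claim~\ref{cl:edge},
\begin{equation}\label{mono}
\pi(S\cup C_x)\le\pi(S_x)\le\pi(C_x).
\end{equation}

\begin{claim}\label{cl:key}
For every admissible set $S$ and every linear order on it,
\begin{equation}\label{key}
\sum_{x\in S}\pi(S_x)^+\ge\kappa\,\pi(S)+\mu^+.
\end{equation}
If equality holds, then $K_r(G)=h$ and $\sigma\ge s$. Moreover, Claim~\ref{cl:link} then holds with equality for $K_r(G-S)$ and for each $K_{r-1}(G-S_x)$; in particular, $\pi(S_x)\ge0$ whenever $|S_x|\le\sigma$.
\end{claim}

\begin{proof}
Classify the cliques that meet $S$ by their first vertex in $S$. This gives
$$
K_r(G)=K_r(G-S)+\sum_{x\in S}K_{r-1}(G-S_x).
$$
Likewise, $e=e(G-S)+\sum_{x\in S}(n-|S_x|)$, that is, $\sum_{x\in S}(\sigma-|S_x|)=q_\sigma+\pi(S)$. By~\eqref{level}, Claim~\ref{cl:link} applies to $S$ and to every $S_x$. Since $K_{r-2}(A_\sigma)-K_{r-2}(A_\sigma^-)=\kappa\omega$, we obtain
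$$
h\ge K_r(G)\ge L_\sigma+\omega\Bigl(\kappa\,\pi(S)-\sum_{x\in S}\pi(S_x)^+\Bigr).
$$
All assertions now follow from Claims~\ref{cl:lines} and~\ref{cl:link}.
\end{proof}

We now look for a set that gives equality in~\eqref{key}. Let $\gamma\in[0,1)$ be the maximum of $\pi(S)/f(S)$ over admissible sets. Then
\begin{equation}\label{ratio}
\pi(S)^+\le\gamma f(S)\quad\mbox{whenever }f(S)\ge0.
\end{equation}
Among the admissible sets that attain the maximum, let $N$ be a largest one. Put
$$
d=|N|,\qquad \delta=\kappa+1-d,\qquad F=f(N),\qquad P=\pi(N)=\gamma F,\qquad \eps=F-P.
$$
Compare $N$ with $N\cup\{z\}$ and with $N\setminus\{x\}$, using~\eqref{add} and~\eqref{ratio}. As $\gamma<1$ and set sizes are integers, we get
\begin{equation}\label{local}
|N\cup C_z|\ge\sigma\quad\mbox{for }z\notin N,\qquad\qquad |N\cup C_x|\le\sigma-\gamma\quad\mbox{for }x\in N.
\end{equation}
In particular, by~\eqref{add}, we have $\pi(S)\le P$ for every $S\supseteq N$.

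In the next three claims we assume that $\gamma>0$, so that $P\ge1$ and $\eps<F$. By~\eqref{key}, \eqref{mono} and \eqref{ratio}, and by the identities \eqref{piform} and~\eqref{degsum}, every admissible $S$ satisfies
\begin{equation}\label{avg}
\kappa\,\pi(S)+\mu^+\le\sum_{x\in S}\pi(C_x)^+\le\gamma\bigl((\kappa+1)f(S)+\mu-\pi(S)-e(S)\bigr).
\end{equation}

\begin{claim}\label{cl:small}
We have $e(N)\le\min(\eps,\eps+\mu)$, $\mu\le P$ and $\bar e(N)\le\delta F+\eps$. Also, $0\le\delta\le2$, and $\gamma\le1/2$ if $\delta=2$.
\end{claim}

\begin{proof}
For $S=N$, the right-hand side of~\eqref{avg} is $\kappa P+\gamma(\eps+\mu-e(N))$. Hence $\gamma e(N)\le\gamma(\eps+\mu)-\mu^+$. This gives the first inequality and, as $\gamma\eps=(1-\gamma)P$, the second. By~\eqref{piform},
$$
0\le\bar e(N)=\delta F+\mu-P+e(N)\le\delta F+\eps,
$$
which implies $\delta\ge0$.

Now order $S=N$ uniformly at random. A given neighbour of $x\in N$ in $N$ precedes $x$ with probability $1/2$, and two given neighbours both do so with probability $1/3$. By~\eqref{add} and Claim~\ref{cl:edge}, the expectation of $\pi(S_x)$ is thus at most $\frac23\pi(C_x)+\frac13\pi(N\cup C_x)$. The function $t\mapsto t^+$ is convex and non-decreasing, so by~\eqref{mono} the expectation of $\pi(S_x)^+$ is at most $\frac23\pi(C_x)^++\frac13P$. Therefore~\eqref{key} and~\eqref{avg} give
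$$
\kappa P+\mu^+\le\tfrac23\bigl(\kappa P+\gamma(\eps+\mu)\bigr)+\tfrac13dP.
$$
Hence $(\delta-1)P\le2\gamma\eps=2(1-\gamma)P$, that is, $\delta\le3-2\gamma$.
\end{proof}

\begin{claim}\label{cl:max}
We have $\pi(C_y)\le P$ for every $y\in N$.
\end{claim}

\begin{proof}
Suppose that $\pi(C_y)\ge P+1$. Let $a=|N\setminus C_y|$ and $u=|C_y\setminus N|$. Then $a\ge1$, because supersets of $N$ have deficit at most $P$. By~\eqref{local}, $u\le\sigma-1-d=\kappa-F$. We have $f(C_y)=F+u-a$. Looking at the pairs between $C_y\setminus N$ and $C_y\cap N$, we see that $e(C_y)\ge u(d-a)-\bar e(N)$. Apply~\eqref{avg} to $S=C_y$ and subtract $\kappa P=\gamma\kappa F$ from both sides:
$$
\kappa+\mu^+\le\gamma\bigl(\eps+\mu-1+\delta u-a(\kappa+1-u)+\bar e(N)\bigr).
$$
Here $a(\kappa+1-u)\ge F+1$ and $\bar e(N)\le\delta F+\eps$, so
$$
\kappa\le\gamma\delta u+\gamma(\delta-1)F+2\gamma\eps-2\gamma.
$$
Claim~\ref{cl:small} gives $\gamma\delta\le1$ and $\gamma(\delta-1)\le1/2$. Also, $2\gamma\eps=2\gamma(1-\gamma)F\le F/2$. Thus $\kappa<u+F$, a contradiction.
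\end{proof}

\begin{claim}\label{cl:zero}
If $\delta=0$, then $e(N)=\bar e(N)=0$ and $\mu=P$.
\end{claim}

\begin{proof}
Let $p=P-\mu^+\ge0$. For $y\in N$, let $\lambda_y=P-\pi(C_y)\ge0$ and $D_y=d-|C_y|$. By~\eqref{ratio},
\begin{equation}\label{Dlambda}
D_y>0\quad\mbox{implies}\quad\lambda_y\ge1.
\end{equation}
Since $d=\kappa+1$, inequality~\eqref{key} for $S=N$ reads $\sum_{y\in N}(P-\pi(S_y)^+)\le p$. All terms are non-negative by~\eqref{mono} and Claim~\ref{cl:max}.

Put any given $y\in N$ last, so that $S_y=N\cup C_y$. If $\pi(S_y)<0$, then the last term is $P\ge p$, so~\eqref{key} is an equality; this is impossible by Claim~\ref{cl:key} and~\eqref{local}. Hence
\begin{equation}\label{pbounds}
\pi(C_y)\ge\pi(N\cup C_y)\ge P-p\ge0\quad\mbox{for all }y\in N,\qquad\qquad\sum_{y\in N}\lambda_y\le p.
\end{equation}
By~\eqref{piform}, $e(N)=\bar e(N)+P-\mu\ge\bar e(N)+p$. So~\eqref{degsum} gives
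\begin{equation}\label{Dsum}
\sum_{y\in N}D_y=2e(N)-\bar e(N)\ge\bar e(N)+2p.
\end{equation}
If $p=0$, then $\mu=P$, and all $D_y\le0$ by~\eqref{Dlambda} and~\eqref{pbounds}. Then $\bar e(N)=e(N)=0$, as required.

Suppose that $p>0$. Among the vertices $x\in N$ with $D_x>0$, choose one that minimizes $\lambda_x/D_x$. By~\eqref{pbounds} and~\eqref{Dsum}, we have $\lambda_x(\bar e(N)+2p)\le D_xp$. Since $\lambda_x\ge1$, it follows that $D_x\ge2$ and
\begin{equation}\label{choice}
\lambda_x\,\bar e(N)\le(D_x-2)p\le(D_x-2)P.
\end{equation}

Let $Q=\{y\in N:C_y\subseteq N\}$, so that $|N\setminus Q|\le\bar e(N)$. Each $y\in Q$ has $\pi(C_y)\ge\pi(N)$ by~\eqref{mono}, so $C_y=N$ by~\eqref{Dlambda}. In particular, $Q\subseteq C_x$. Let $a=|N\setminus C_x|\ge D_x$. We apply~\eqref{key} to the admissible set $S=C_x$, ordered so that $Q$ comes last. The terms of the sum are bounded as follows.
\begin{itemize}
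\item If $y\in Q$, then $S_y=N\cup C_x$, so $\pi(S_y)^+\le\pi(C_x)$.
\item There are at most $\bar e(N)-a$ other vertices $y\in C_x\cap N$. Each has $\pi(S_y)^+\le P=\pi(C_x)+\lambda_x$.
\item If $z\in C_x\setminus N$, then $\pi(S_z)^+\le\gamma f(C_z)$, where $f(C_z)=|C_z\cap N|+(|N\cup C_z|-\sigma)$ because $\sigma-d=\beta$. By~\eqref{add} and~\eqref{pbounds}, these values $f(C_z)$ sum to at most $\bar e(N)+p\le e(N)\le\eps<F$. So these vertices contribute less than $P$ in total.
\end{itemize}
As $|C_x\cap N|=\kappa+1-a$, we obtain
$$
\kappa\,\pi(C_x)<(\kappa+1-a)\pi(C_x)+(\bar e(N)-a)\lambda_x+P.
$$
This implies $(a-1)P<\lambda_x\bar e(N)+P$. By~\eqref{choice} we get $a<D_x$, a contradiction.
\end{proof}

We can now see that~\eqref{key} is an equality for $S=N$ and every order, and that one of the following three cases occurs.
\begin{enumerate}
\item $\gamma=0$. All terms on the left of~\eqref{key} vanish, so $\mu\le0$.
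\item $\gamma>0$ and $\delta=0$. By Claims~\ref{cl:max} and~\ref{cl:zero}, the left-hand side is at most $(\kappa+1)P=\kappa P+\mu$.
\item $\gamma>0$ and $\delta\ge1$. By Claim~\ref{cl:max}, the left-hand side is at most $dP\le\kappa P$. Hence $d=\kappa$, $\mu\le0$, and $\pi(S_x)=P$ for all $x\in N$ and all orders.
\end{enumerate}
By Claim~\ref{cl:key}, we have $K_r(G)=h$ and $\sigma\in\{s,s+1\}$. It remains to prove that $G\in\E(n,e)$.

Let $G'=G-N$. We will use the following observation:
\begin{equation}\label{rest}
\mbox{if $C_x\subseteq N$ for some $x\in N$, then $G'\in\E(v(G'),e(G'))$.}
\end{equation}
For $r=3$, Claim~\ref{cl:key} shows that $K_3(G')=h_3(v(G'),e(G'))$, and induction applies. For $r\ge4$, put $x$ last, so that $S_x=N$ and hence $K_{r-1}(G')=h_{r-1}(v(G'),e(G'))$. Induction applies again, because $e(G')\ge t_{k-2}(v(G'))$. The last inequality follows from Lemma~\ref{lm:linear} if $d<\sigma$. Otherwise $d=\sigma$ and $P=0$ by~\eqref{local}, and it holds with equality.

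\case{1.} Putting $x\in N$ last, we get $\pi(N\cup C_x)\ge0$ from Claim~\ref{cl:key} and~\eqref{local}. Since $N$ is a largest admissible set, $C_x\subseteq N$. So $G=G'\vee G[N]$ and~\eqref{rest} applies. Note also that $m=\mu=0$ if $\sigma=s+1$.

If $d=\sigma$, then $G[N]$ is triangle-free by Claim~\ref{cl:edge}, and $G'=A_\sigma$ by Lemma~\ref{lm:family}(a). So $G$ is of type (E1) or (E3).

If $d<\sigma$, then $N$ is independent by Claim~\ref{cl:edge}, and $P=0$ means that $q_\sigma=d(\sigma-d)$. Recall that $(b-1)(c+1)<q_s=bc-m$ and $q_{s+1}=b(c+1)-m$. It follows that $m=0$ and $d\in\{b,\sigma-b\}$. If $d=b$, then $G'=T_{k-1}(n-b)$ by Lemma~\ref{lm:family}(a), and $G$ is of type (E2). Otherwise $d\in\{c,c+1\}$ and $G'$ has parameters $(k-1,b,\kappa,0)$. If $\kappa=c$, then $G=G'\vee I_d$ has the same type as $G'$. If $\kappa=c+1$, then all parts of $A$ have size $c+1$ and $d=c$. In this case $G'$ is of type (E1), and $G$ is of type (E3).

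\case{2.} Here $\mu=P>0$, so $\sigma=s+1$ and $(\beta,\kappa,\mu)=(b,c,m)$. By Claim~\ref{cl:zero}, $G=G'\vee I_{c+1}$, where $G'$ has parameters $(k-1,b,c,m)$. By~\eqref{rest}, $G'$ is of one of the four types, and $G$ has the same type.

\case{3.} First, $\kappa=c$. Otherwise $\sigma=s$, $\kappa=c+1$ and $\beta=b-2$. Then $F=c-b+3$ and $\mu=m-2(c-b+2)$, so $\eps+\mu<0$, contrary to Claim~\ref{cl:small}.

Let $(\hat b,\hat m)=(b,m)$ if $\sigma=s$. If $\sigma=s+1$, then $m=0$, and we let $(\hat b,\hat m)=(b+1,c-b)$. In both cases
$$
d=c,\qquad \sigma=\hat b+c,\qquad F=c+1-\hat b,\qquad \mu=\hat m-F.
$$
As $0<P<F$, the graph $G'$ has parameters $(k-1,\hat b,c,P)$. By~\eqref{piform}, $\bar e(N)-e(N)=\hat m-P$.

Every $x\in N$ has $\pi(C_x)=P$, so $|C_x|\ge c$ by~\eqref{ratio}. By~\eqref{degsum}, $\sum_{x\in N}(|C_x|-c)\le\hat m-P<c$. So some $C_x$ has size $c$ and deficit $P$, and we could have chosen it as $N$. Thus we may assume that $N=C_x$, and~\eqref{rest} applies.

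For every $y\in N$ we have $\pi(N\cup C_y)=P$. By~\eqref{add} and~\eqref{local}, every $z\notin N$ with a non-neighbour in $N$ therefore satisfies $|C_z\setminus N|=\hat b$.

If there is no such $z$, then $N$ is independent by Claim~\ref{cl:edge}. So $\hat m=P<F$, which forces $\sigma=s$, and $G=G'\vee I_c$ has the same type as $G'$.

Otherwise, by Lemma~\ref{lm:family}(b), $G'$ is of type (E2), and all non-edges leaving $N$ end at vertices of $I_{\hat b}$ that lost no edge in $G'$. At least one vertex of $I_{\hat b}$ did lose an edge, since $P>0$. So $|C_y\cup C_{y'}|<c+\hat b=\sigma$ for all $y,y'\in N$, and $N$ is independent by Claim~\ref{cl:edge}. Hence $G$ arises from $T_{k-1}(n-\hat b)\vee I_{\hat b}$ by deleting $P+\bar e(N)=\hat m$ edges according to rule (E2). Thus $G$ is of type (E2) or (E3).

\medskip
In all cases $G\in\E(n,e)$. Theorem~\ref{th:ind} is proved, and with it Theorems~\ref{th:value} and~\ref{th:structure}.

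\end{document}
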